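\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Ra}{\mathrm{Ra}}
\newcommand{\dd}{\mathrm d}
\newcommand{\var}{\mathrm{var}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\en}[1]{[\![#1]\!]}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem*{mt}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
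\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{Three-dimensional Rayleigh--B\'enard convection\\ with a randomly heated bottom plate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the three-dimensional Boussinesq system between two rigid plates, at arbitrary finite Prandtl and Rayleigh numbers. The only random quantity is the temperature of the bottom plate. Its fluctuations have a power-law spectrum and are able to cancel the imposed temperature difference; Gaussian fluctuations may have any amplitude. We prove that every Markov selection of Leray--Hopf solutions has a unique stationary measure and converges to it exponentially fast in total variation. For bounded noise and large Prandtl number, this measure does not depend on the selection. The proof shows that the streaming produced by the small scales of the noise lets the wall temperature control the velocity.

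\medskip\noindent
{\bf AMS subject classifications:} 35Q35, 37A25, 76E06, 76M35, 93B07

\smallskip\noindent
{\bf Keywords:} Boussinesq system, boundary noise, Markov selections, exponential mixing, boundary layers, Carleman estimates
\end{abstract}

\tableofcontents

\section{Introduction}
\label{s1}

In a convection experiment, the fluid is driven only through its walls. When the bottom is much warmer than the top, the motion is irregular, and one describes it by averages such as the mean heat flux. For the deterministic equations these averages may depend on the initial state. However, the temperature of a real plate is never exactly constant, and one may ask whether its fluctuations suffice to single out one statistical regime.

We address this question for the Boussinesq system
\begin{align}
\p_tu+u\cdot\nabla u-\nu\Delta u+\nabla p&=\nu\Ra\,T\,\mathbf e_3,\qquad \diver u=0,\label{eq-u}\\
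\p_tT+u\cdot\nabla T-\Delta T&=0\label{eq-T}
\end{align}
in the layer $D=\T^2\times(0,1)$, where $\T=\R/2\pi\Z$ and $x=(x',x_3)$. Here $u$, $p$, $T$ are the velocity, pressure and temperature, $\nu>0$ is the Prandtl number, and $\Ra>0$ is the Rayleigh number. The plates are rigid, and the temperature is measured from that of the top plate:
\begin{equation}\label{bc}
u|_{\p D}=0,\qquad T|_{x_3=1}=0,\qquad T|_{x_3=0}=T_b+\eta(t,x').
\end{equation}
The number $T_b$ is arbitrary. The random function $\eta$ is renewed at integer times:
\begin{equation}\label{eta}
\eta(t,x')=\eta_k(t-k+1,x')\quad\text{for }k-1\le t<k,
\end{equation}
where $\eta_1,\eta_2,\dots$ are i.i.d.\ random fields. There is no forcing inside the fluid.

Boundary fluctuations were the motivation of F\"oldes and Shirikyan~\cite{FS}. They proved exponential mixing in the dual-Lipschitz metric for a model with two simplifications. The Prandtl number is infinite, which makes the problem well posed, and the fluctuations are represented by a bounded heat source of large amplitude in a layer of positive thickness. In this paper we remove both simplifications.

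For finite $\nu$, solutions of \eqref{eq-u}--\eqref{bc} exist globally in the Leray--Hopf class, and their uniqueness is not known. A \emph{Markov selection} is a measurable rule, possibly randomised, which chooses such a solution on $[k-1,k]$ from the state at time $k-1$ and the field~$\eta_k$. Each selection turns $(u(k),T(k))$ into a Markov chain. We make three assumptions on the noise, stated precisely in Section~\ref{s3}.
\begin{description}
\item[Spectrum.] The field $\eta_k$ is a Fourier series in $(t,x')$ whose coefficients have size $|j|^{-r}$, with a sufficiently large exponent~$r$.
\item[Non-degeneracy.] After normalisation, the coefficients are i.i.d.\ and have a regular density.
\item[Amplitude.] The constant function $-T_b$ lies in the support of the law of~$\eta_k$.
\end{description}
For Gaussian noise, the last condition holds however small the amplitude is.

\begin{mt}
For all $\nu,\Ra>0$ and $T_b\in\R$, every Markov selection for \eqref{eq-u}--\eqref{eta} has a unique stationary measure. For any initial state of finite energy, the law of $(u(k),T(k))$ converges to it exponentially fast in total variation. If the noise is bounded and $\nu$ is large enough, the stationary measure is the same for all selections.
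\end{mt}

Two difficulties have to be overcome. First, two nearby solutions might separate after a singularity, so it is not enough to bring them together asymptotically. Their laws must overlap while both are still regular, and this calls for exact null controllability of the linearised system. Second, the system linearised at rest is not even approximately controllable by the wall temperature, since horizontal shear flows do not feel it. Nor does the unique continuation argument of~\cite{FS} apply. The dual problem is now observed only through the heat flux on the plate, which leaves the Cauchy data of the velocity unknown.

We recover these data from the noise itself. A thermal wave travelling along a wall drives a mean flow through its Reynolds stress; this is the classical ``moving flame'' effect~\cite{Dav}. The noise contains such waves at all small scales. A perturbation of the wall temperature that is in phase with them changes the Reynolds stress at first order, and so acts on the velocity. In Section~\ref{s5} we show that, with overwhelming probability, this determines the missing Cauchy data with only a polynomial loss. Such a loss is compatible with exact controllability.

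Let us recall the earlier work. Unique ergodicity for convection with volume noise was proved in~\cite{FGRT} on the two-dimensional torus, and in~\cite{FGRW,FGR} between plates, in two dimensions or at infinite Prandtl number. In three dimensions and for finite~$\nu$, those papers construct stationary states and study their limit as $\nu\to\infty$. We know of no earlier uniqueness theorem in that case. Markov solutions of the 3D Navier--Stokes system were shown to be ergodic in \cite{DD,Oda,FR,RX,ADX}, with noise acting on all, or all but finitely many, modes of the velocity. From these works we take the idea of comparing solutions during a period of regularity. For the 2D Navier--Stokes system, noise in a few Fourier modes is treated in~\cite{HM06,KNS}, noise in a subdomain in~\cite{Shi15,LXZ}, and a random boundary velocity in~\cite{Shi21}. On the control side, Le Balc'h~\cite{LB} studied approximate controllability by the wall temperature for the 2D system linearised at rest. Coron and Lissy~\cite{CL} used the nonlinearity to control the 3D Navier--Stokes system with a single force component.

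Several tools are borrowed. The regularised Gramian and the integration by parts in Section~\ref{s4} follow Hairer and Mattingly~\cite{HM06}; see \cite{LX1,LX2} for related links between observability and smoothing of Markov semigroups. Extracting information from the roughness of the noise is in the spirit of Norris' lemma, as used in~\cite{HM06,KNS}. The iteration on shrinking time intervals is due to Lebeau and Robbiano~\cite{LR}. The Carleman weights are of the type introduced by Fursikov and Imanuvilov~\cite{FI}, and boundary terms are absorbed by parabolic regularity, as in~\cite{CG}.

The result has two limitations. Unlike~\cite{FS}, we need polynomial bounds from above and below on the spectrum of the noise. Also, for general $\nu$ we do not prove that different selections have the same stationary measure. Corollary~\ref{cor} shows that they do, unless singularities occur with positive frequency.

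Section~\ref{s2} collects the basic facts on solutions, and Section~\ref{s3} contains the precise statements. In Section~\ref{s4} they are deduced from an observability property, which is proved in Section~\ref{s5}. Two auxiliary results are placed in the appendix.

\subsubsection*{Notation and conventions}
We set $J=[0,1]$ and regard $J\times\T^2$ as a subset of $\T^3$. The $L^2$ norm and inner product are $\|\cdot\|$ and $(\cdot,\cdot)$. We write $H^1_\sigma$ for the divergence-free fields in $H^1_0(D,\R^3)$ and $L^2_\sigma$ for their closure in~$L^2$. A state $U=(u,T)$ belongs to $H=L^2_\sigma\times L^2$, and we also use $\cV=H^1_\sigma\times L^2$ and the equivalent norm on~$H$ given by
$$
\en{U}^2=(8\nu\Ra^2)^{-1}\|u\|^2+\|T\|^2.
$$
The real trigonometric basis on $\T^3$ is $e_0=1$, $e_j=\cos(j\cdot(t,x'))$, $e_{-j}=\sin(j\cdot(t,x'))$, where the first non-zero coordinate of $j\in\Z^3$ is positive. We put $\langle j\rangle=1+|j|$ and $\|\mu\|_\var=\sup_\Gamma|\mu(\Gamma)|$. The relation $X\lesssim Y$ means $X\le CY$, with a constant $C$ that may depend on the parameters of the equations and of the noise.

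\section{Initial-boundary value problem and Markov process}
\label{s2}

The material of this section is classical in nature; see~\cite{Tem,Hey} for the Navier--Stokes system. We give details where the boundary data play a role.

\subsection{Weak solutions and Markov selections}

Let $U_0\in H$ and $\eta\in C^2(\T^3)$. Take $\chi\in C^1(J\times\overline D)$ satisfying the conditions on~$T$ in~\eqref{bc}, and put $\theta=T-\chi$. A \emph{weak solution} on~$J$ is a weakly continuous curve $U:J\to H$ with $U(0)=U_0$, $u\in L^2(J,H^1_\sigma)$ and $\theta\in L^2(J,H^1_0)$, which solves \eqref{eq-u}, \eqref{eq-T} in the sense of distributions and satisfies
\begin{align}
\|u(t)\|^2+2\nu\int_s^t\|\nabla u\|^2&\le\|u(s)\|^2+2\nu\Ra\int_s^t(T,u_3),\label{en-u}\\
\|\theta(t)\|^2+2\int_s^t\|\nabla\theta\|^2&\le\|\theta(s)\|^2+2\int_s^t\bigl((\chi u-\nabla\chi,\nabla\theta)-(\p_t\chi,\theta)\bigr)\label{en-T}
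\end{align}
for $s=0$ and almost every $s\in J$, and all $t\in[s,1]$. We call these times $s$ \emph{admissible}. The definition does not depend on~$\chi$, because the difference of two choices is a test function for~\eqref{eq-T}.

Galerkin's method shows that the set $\cW(U_0,\eta)$ of weak solutions is non-empty. By the Aubin--Lions lemma and weak lower semicontinuity, it is compact in the Polish space $\cY=L^2(J,H)\cap C(J,H^{-1})$, and the graph of~$\cW$ is closed. Hence $\cW$ has a Borel selection \cite[Theorem~18.18]{Kec}.

More generally, a \emph{Markov selection} is any Markov kernel that assigns to $(U_0,\eta)$ a probability measure on $\cY$ concentrated on $\cW(U_0,\eta)$. Applying it successively with $\eta_1,\eta_2,\dots$ gives a random solution on $\R_+$. Its values at integer times form a Markov chain in~$H$, whose transition function is denoted by $P_k(U_0,\Gamma)$.

\subsection{Dissipativity}

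\begin{proposition}\label{p-diss}
There are $q<1$ and $C$, depending only on $\Ra$ and $\min(\nu,1)$, such that every weak solution satisfies, with $R=\|T_b+\eta\|_{C^1}$,
\begin{align}
\en{U(1)}^2&\le q\en{U_0}^2+C(R^2+R^3),\label{lyap}\\
\sup_J\en{U}^2+\int_J\|\nabla u\|^2&\le C\bigl(\en{U_0}^2+R^2+R^3\bigr).\label{bound}
\end{align}
\end{proposition}

\begin{proof}
We use a Hopf extension. Let $\chi_0:\R_+\to[0,1]$ be smooth, with $\chi_0(0)=1$ and $\chi_0=0$ on $[1,\infty)$. Set $\e=(1+6\Ra R)^{-1}$ and $\chi=(T_b+\eta)\chi_0(x_3/\e)$. Then $\|\chi u\|\le R\e\|\nabla u\|$ and $\|\chi\|_{H^1}^2+\|\p_t\chi\|^2\le CR^2/\e$. By the inequalities of Poincar\'e and Young, \eqref{en-u} and \eqref{en-T} give the integrated form of
\begin{align*}
\p_t\|u\|^2+\nu\|\nabla u\|^2&\le2\nu\Ra^2\bigl(\|\nabla\theta\|^2+\|\chi\|^2\bigr),\\
\p_t\|\theta\|^2+\|\nabla\theta\|^2&\le2R^2\e^2\|\nabla u\|^2+CR^2/\e .
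\end{align*}
Divide the first line by $8\nu\Ra^2$ and add the second. Since $2R^2\e^2\le(16\Ra^2)^{-1}$, the function $y=\en{(u,\theta)}^2$ satisfies
$$
\p_ty+\tfrac14\min(\nu,1)\,y+(32\Ra^2)^{-1}\|\nabla u\|^2\le C(R^2+R^3).
$$
It remains to apply Gronwall's lemma and to use $\|T-\theta\|\le CR$.
\end{proof}

\begin{lemma}\label{l-reg}
There are absolute constants $c_1>0$ and $C_1\ge2$ with the following property. Suppose that a weak solution satisfies $\Ra^2\sup_J\|T\|^2\le Y\le c_1\nu^2$, where $Y>0$, and that $\|\nabla u(s)\|^2\le C_1Y$ for an admissible~$s$. Then $u\in L^2([s,1],H^2)\cap H^1([s,1],L^2)$, and $\|\nabla u\|^2\le C_1Y$ on $[s,1]$. If $\int_J\|\nabla u\|^2\le Y$, such a time~$s$ exists.
\end{lemma}

\begin{proof}
Regard \eqref{eq-u} as the Navier--Stokes system with a given force. By weak--strong uniqueness, $u$ coincides with the strong solution issued from $u(s)$ as long as the latter exists. The function $y=\|\nabla u\|^2$ then satisfies $y'+\nu y\le C\nu^{-3}y^3+C\nu Y$. If $C_1$ is large and $c_1$ is small, then $y'<0$ at the level $y=C_1Y$, and the claim follows.
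\end{proof}

\subsection{Regularity of the resolving operator}
\label{s-res}

A weak solution is \emph{strong} if it belongs to the space $\cX$ defined by
$$
u\in L^2(J,H^2\cap H^1_\sigma)\cap H^1(J,L^2),\qquad T\in L^2(J,H^1)\cap H^1(J,H^{-1}).
$$
The condition on $T$ follows from that on~$u$. Let $\Sigma\subset\cV\times C^2(\T^3)$ be the set of data having a strong solution~$U$, and put $\cS(U_0,\eta)=U(1)$. The linearised system for $V=(v,\vartheta)$ is
\begin{equation}\label{lin}
\begin{gathered}
\p_tv-\nu\Delta v+u\cdot\nabla v+v\cdot\nabla u+\nabla\pi=\nu\Ra\,\vartheta\,\mathbf e_3,\qquad\diver v=0,\\
\p_t\vartheta-\Delta\vartheta+u\cdot\nabla\vartheta+v\cdot\nabla T=0,\qquad
v|_{\p D}=0,\quad\vartheta|_{x_3=1}=0,\quad\vartheta|_{x_3=0}=\zeta.
\end{gathered}
\end{equation}
We denote by $\cR(t,s):H\to H$ its resolving operator for $\zeta=0$ and $\frac14\le s\le t$.

\begin{proposition}\label{p-strong}
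\textup{(i)} If $(U_0,\eta)\in\Sigma$, the strong solution is the only weak solution.

\textup{(ii)} The set $\Sigma$ is open, and the map $(U_0,\eta)\mapsto U$ is smooth from $\Sigma$ to~$\cX$.

\textup{(iii)} For every $n$ there is $k(n)\ge2$ such that this map is smooth from $\Sigma\cap(\cV\times C^{k(n)})$ to $C^n([\frac14,1]\times\overline D)$.
\end{proposition}

\begin{proof}
(i) Let $(u,T)$ be strong, let $(\tilde u,\tilde T)$ be weak, and let $(v,\vartheta)$ be their difference. Serrin's argument gives the integrated form of
$$
\p_t\|v\|^2+\nu\|\nabla v\|^2\lesssim\|u\|_{L^\infty}^2\|v\|^2+\|\vartheta\|_{H^{-1}}^2.
$$
Testing $\p_t\vartheta-\Delta\vartheta+\diver(u\vartheta+v\tilde T)=0$ with $(-\Delta)^{-1}\vartheta$, we get
$$
\p_t\|\vartheta\|_{H^{-1}}^2+\|\vartheta\|^2\lesssim\|u\|_{L^\infty}^2\|\vartheta\|_{H^{-1}}^2+\|\tilde T\|^2\|v\|_{L^3}^2.
$$
Since $\|v\|_{L^3}^2\lesssim\|v\|\|\nabla v\|$ and $u\in L^2(J,L^\infty)$, Gronwall's lemma yields $(v,\vartheta)=0$.

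(ii) After subtracting $(T_b+\eta)(1-x_3)$ from $T$, the equations define a polynomial map on $\cX\times C^2$ with values in $L^2(J,L^2_\sigma\times H^{-1})$. By the same energy estimates, one derivative higher, the linearised initial-boundary value problem is an isomorphism. The implicit function theorem applies.

(iii) This is the usual bootstrap of Stokes and heat regularity with cut-offs in time. It is applied to $U$ and then to the linear equations satisfied by its derivatives with respect to the data.
\end{proof}

The dual of \eqref{lin}, for $\varphi=(w,\psi)$ vanishing on $\p D$, is
\begin{equation}\label{dual}
\begin{gathered}
\p_tw+\nu\Delta w+u\cdot\nabla w-\textstyle\sum_jw_j\nabla u_j-\psi\nabla T=\nabla\varpi,\qquad\diver w=0,\\
\p_t\psi+\Delta\psi+u\cdot\nabla\psi+\nu\Ra\,w_3=0 .
\end{gathered}
\end{equation}
It is solved backwards in time. If $U$ is bounded in $C^n([\frac14,1]\times\overline D)$, with $n$ large in terms of $i$ and~$k$, the standard smoothing estimate reads
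\begin{equation}\label{smooth}
\|\p_t^i\varphi(t)\|_{H^k}\lesssim h^{-(k+2i-l)/2}\|\varphi(t+h)\|_{H^l},\qquad l\in\{0,1\},\quad k+2i\ge l,
\end{equation}
for $\frac14\le t<t+h\le1$. It follows from time-weighted energy estimates for $\p_t^i\varphi$ and elliptic regularity. The same bound holds, forwards in time, for \eqref{lin} with $\zeta=0$.

Below we use only a fixed number of derivatives of~$U$, which does not depend on any parameter. We fix an absolute integer $n_0$ sufficient for all these uses, and set
$$
k_0=k(n_0),\qquad r_0=3k_0+8.
$$

\section{Main result}
\label{s3}

We impose the following conditions on the fields $\eta_k$ in \eqref{eta}.
\begin{itemize}
\item[\bf(D)] {\sl There are $a>0$, an integer $r\ge r_0$, and numbers $b_j$ with $C^{-1}\langle j\rangle^{-r}\le b_j\le C\langle j\rangle^{-r}$ such that
$$
\eta_k=a\sum_{j\in\Z^3}b_j\,\xi_{jk}\,e_j .
$$
The random variables $\xi_{jk}$ are i.i.d.\ and have finite moments of all orders. Their density $\rho$ is absolutely continuous, and $\int_{\{\rho>0\}}(\rho')^2/\rho<\infty$.}
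\item[\bf(A)] {\sl The numbers $0$ and $-T_b/(ab_0)$ belong to $\supp\rho$.}
\end{itemize}
For Gaussian $\rho$, condition (A) holds for every $a>0$. If $\supp\rho=[-1,1]$, it means that $a\ge|T_b|/b_0$, whatever $\nu$ and $\Ra$ are. By (D), the law $\ell$ of $\eta_k$ is a measure on $E=H^{r-2}(\T^3)\subset C^{k_0}(\T^3)$ with finite moments.

\begin{theorem}\label{t-main}
Let $\nu,\Ra>0$ and $T_b\in\R$, and assume \textup{(D)} and \textup{(A)}. There are $C,\gamma>0$ such that the following holds for every Markov selection.
\begin{description}
\item[Uniqueness.] The chain has a unique stationary measure $\mu$ on $H$, and $\int\|U\|^2\mu(\dd U)<\infty$.
\item[Exponential mixing.] For all $U_0\in H$ and $k\ge0$,
\begin{equation}\label{mix}
\|P_k(U_0,\cdot)-\mu\|_\var\le Ce^{-\gamma k}\bigl(1+\|U_0\|^2\bigr).
\end{equation}
\end{description}
\end{theorem}

\begin{corollary}\label{cor}
Under the same hypotheses, the following assertions hold.
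\begin{description}
\item[Heat flux.] For each selection, $k^{-1}\int_0^k\!\int_Du_3T\,\dd x\,\dd t$ converges almost surely to a constant that does not depend on~$U_0$.
\item[Alternative.] Either all selections have the same stationary measure $\mu$, and $(\mu\otimes\ell)(\Sigma)=1$; or, for every selection and every $U_0$, the intervals $[k-1,k]$ on which the solution is not strong almost surely have positive density.
\item[Large Prandtl number.] If $\rho$ has compact support, there is $\nu_*$, depending only on $\Ra$, $T_b$ and $\sup\{\|\eta\|_{C^1}:\eta\in\supp\ell\}$, such that the first alternative holds for $\nu\ge\nu_*$.
\end{description}
\end{corollary}

The proof of Theorem~\ref{t-main} rests on Harris' theorem, recalled in the appendix. A Lyapunov function is given by Proposition~\ref{p-diss}. Condition~(A) lets every solution reach a neighbourhood of the state of rest, where it is strong. It remains to show that the transition probabilities from nearby regular states overlap. This is the content of the next result, which needs no condition on the amplitude.

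\begin{theorem}\label{t-tv}
Assume \textup{(D)}, and let $(\hat U_0,\hat\eta)\in\Sigma$ with $\hat\eta\in E$. There are open balls $B\subset\cV$ and $\cO\subset E$, centred at $\hat U_0$ and $\hat\eta$, with $B\times\cO\subset\Sigma$ and the following property. Let $\Theta:E\to[0,1]$ be a $C^1$ function with bounded derivative, supported in a smaller concentric ball, and let $\lambda_{U_0}$ be the image of the measure $\Theta\ell$ under $\cS(U_0,\cdot)$. Then
\begin{equation}\label{tv}
\|\lambda_{U_0}-\lambda_{U_0'}\|_\var\le C\|U_0-U_0'\|_\cV\quad\text{for }U_0,U_0'\in B.
\end{equation}
\end{theorem}

\section{Proof of exponential mixing}
\label{s4}

\subsection{Reduction to Theorem~\ref{t-tv}}

We check the hypotheses of Theorem~\ref{t-harris} for the function $\en{U}^2$. The drift condition follows from~\eqref{lyap}.

The constant $\hat\eta=-T_b$ belongs to $\supp\ell$. Indeed, by (A) any finite set of coefficients is close to that of $\hat\eta$ with positive probability, and a sufficiently remote tail is small with probability at least~$\frac12$. For the data $(0,\hat\eta)$, the zero function is a strong solution. Apply Theorem~\ref{t-tv} at this point, with $\Theta=1$ near~$\hat\eta$. All the measures $\lambda_{U_0}$ have the same mass $m=\int\Theta\,\dd\ell>0$. By Proposition~\ref{p-strong}(i), every selection satisfies $P_1(U_0,\cdot)\ge\lambda_{U_0}$ for $U_0\in B$. Choose a ball $B'\subset B$ centred at $0$ on which the left-hand side of \eqref{tv} is at most $m/2$.

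Fix $R>0$ and a small $\delta>0$. Suppose that $\en{U_0}\le R$ and $\|\eta_k-\hat\eta\|_E\le\delta$ for $k\le n$. If $n=n(R,\delta)$ is large, \eqref{lyap} gives $\|U(n-1)\|\lesssim\delta$. Then \eqref{bound} and Lemma~\ref{l-reg} give $\|U(n)\|_\cV\lesssim\delta$. For small $\delta$ we thus have $P_n(U_0,B')\ge\e$, where $\e>0$ depends on $R$ but not on $U_0$ or the selection.

Consequently, $P_{n+1}(U_0,\cdot)\ge\e\bar\lambda_{U_0}$, where $\bar\lambda_{U_0}$ is an average of the measures $\lambda_U$ over $U\in B'$. Any two such averages have a common part of mass at least $m/2$. Hence
$$
\|P_{n+1}(U_0,\cdot)-P_{n+1}(U_0',\cdot)\|_\var\le1-\e m/2\quad\text{if }\en{U_0},\en{U_0'}\le R,
$$
and Theorem~\ref{t-main} follows from Theorem~\ref{t-harris}.

\subsection{Continuity in total variation}
\label{s-tv}

We now prove Theorem~\ref{t-tv}. By Proposition~\ref{p-strong}, we can choose $B$ and a ball $\cO'\subset C^{k_0}$ centred at $\hat\eta$ such that the maps in (ii), and in (iii) with $n=n_0$, are bounded on $B\times\cO'$ together with three derivatives. Let $\cO$ be a ball in $E$ centred at $\hat\eta$ and contained in the ball concentric with $\cO'$ of half the radius. All constants below are uniform on $B\times\cO'$.

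Put $M=r+4$. For an interval $I=[t_0,t_1]\subset[\frac12,\frac34]$, we regard $H^M_0(I\times\T^2)$ as a subspace of $H^M(\T^3)$ and define
$$
\cA:H^M_0(I\times\T^2)\to H,\qquad \cA\zeta=V(t_1),
$$
where $V$ solves \eqref{lin} with $V(t_0)=0$. By the energy estimate, $\cA$, $\cR(t_1,t_0)$ and their derivatives with respect to $\eta\in\cO$ are bounded uniformly in~$I$. The following observability property is proved in Section~\ref{s5}.

\begin{proposition}\label{p-obs}
There are $\alpha>0$ and $N_0$ with the following property. Let $U_0\in B$ and $N\ge N_0$, and let the length $\tau$ of $I$ satisfy $\tau\ge(\ln N)^{-1/5}$. Then there is a Borel set $\Gamma\subset\cO$, with $\ell(\Gamma)\le C_KN^{-K}$ for every $K$, such that for all $\eta\in\cO\setminus\Gamma$ and $\varphi_1\in H$ the inequalities
\begin{equation}\label{hyp}
\|\varphi_1\|\le1,\qquad\|\cA^*\varphi_1\|_{H^M}\le N^{-1}
\end{equation}
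imply $\|\cR(t_1,t_0)^*\varphi_1\|\le N^{-\alpha}$. The constants $C_K$ do not depend on $U_0$, $N$ or~$I$.
\end{proposition}

{\it Step 1: Construction of a control.} Fix $U_0\in B$ and a unit vector $y_0\in\cV$. For $k\ge1$, put
$$
s_k=\tfrac34-\tfrac1{4k},\qquad N_k=\exp(k^{11}),\qquad\beta_k=N_k^{-2}.
$$
Let $\cA_k$ and $\cR_k$ be the operators associated with $[s_k,s_{k+1}]$. For large $k$, Proposition~\ref{p-obs} applies to this interval with $N=N_k$ and gives a set~$\Gamma_k$. Starting from $y_1=D_{U_0}U(\frac12)y_0$, define
$$
\zeta_k=-\cA_k^*(\beta_k+\cA_k\cA_k^*)^{-1}\cR_ky_k,\qquad y_{k+1}=\cR_ky_k+\cA_k\zeta_k .
$$
These are $C^1$ functions of $\eta\in\cO$, and
\begin{equation}\label{steer}
D_{U_0}\cS\,y_0+D_\eta\cS\,(\zeta_1+\dots+\zeta_{k-1})=\cR(1,s_k)y_k .
\end{equation}

{\it Step 2: Decay.} We have $y_{k+1}=L_ky_k$, where $L_k=\beta_k(\beta_k+\cA_k\cA_k^*)^{-1}\cR_k$. For all $\eta\in\cO$,
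$$
\|L_k\|\lesssim1,\qquad\|D_\eta L_k\|\lesssim N_k^2 .
$$
If $\|z\|\le1$, the spectral theorem shows that $\varphi_1=\beta_k(\beta_k+\cA_k\cA_k^*)^{-1}z$ satisfies \eqref{hyp} with $N=N_k$. Since $L_k^*z=\cR_k^*\varphi_1$, we get $\|L_k\|\le N_k^{-\alpha}$ outside~$\Gamma_k$.

Write $[X]=\|X\|+\|D_\eta X\|$. The product rule gives $[y_k]\le C^kN_k^2$ on~$\cO$. If $\eta$ lies in none of the sets $\Gamma_j$ with $k/2\le j<k$, it gives
$$
[y_k]\le C^kN_k^2\exp\bigl(-\alpha(k/2-2)(k/2)^{11}\bigr).
$$
The right-hand side decays faster than any power of $N_k$. So does the measure of the union of these sets, because $N_j\ge N_k^{2^{-11}}$. Moreover, $[\zeta_k]\lesssim N_k^4[y_k]$, with $\zeta_k$ measured in $H^M$. Therefore
\begin{equation}\label{sum}
\sum_{k\ge1}\Bigl(\int_\cO\bigl([y_k]^2+[\zeta_k]^2\bigr)\dd\ell\Bigr)^{1/2}\lesssim1 .
\end{equation}

{\it Step 3: Integration by parts.} Let $f\in C^1(H)$ have a bounded derivative and satisfy $|f|\le1$. Put $F=f\circ\cS$. By \eqref{steer} and \eqref{sum},
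\begin{equation}\label{der}
D_{U_0}\Bigl(\int\Theta F\,\dd\ell\Bigr)y_0=-\sum_{k\ge1}\int\Theta\,(D_\eta F)\zeta_k\,\dd\ell .
\end{equation}
Expand $\zeta_k=\sum_j\zeta_{kj}e_j$, and let $\p_j$ be the derivative in $\eta$ along~$e_j$. Integrating by parts in the coordinate~$\xi_j$, we obtain
$$
\int\Theta\,\zeta_{kj}\,\p_jF\,\dd\ell=-\int F\Bigl(\p_j(\Theta\zeta_{kj})+\frac{\rho'(\xi_j)}{ab_j\rho(\xi_j)}\,\Theta\zeta_{kj}\Bigr)\dd\ell .
$$
Here $|\zeta_{kj}|\lesssim\langle j\rangle^{-M}[\zeta_k]$ and $|\p_j(\Theta\zeta_{kj})|\lesssim\langle j\rangle^{r-2-M}[\zeta_k]$. By (D) and the Cauchy--Schwarz inequality, the integral is $O(\langle j\rangle^{-4})$ times the $L^2(\cO,\ell)$ norm of $[\zeta_k]$. Summing over $j\in\Z^3$ and $k$, we bound \eqref{der} by a constant independent of $f$, $U_0$ and $y_0$. Since $B$ is convex and such functions $f$ determine the total variation norm, \eqref{tv} follows. \qed

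\subsection{Proof of Corollary~\ref{cor}}

Let $Z_k$ be the pair formed by $\eta_k$ and the solution on $[k-1,k]$. If $U_0$ has law $\mu$, the sequence $(Z_k)$ is stationary, and it is ergodic by~\eqref{mix}. So the averages of any integrable function of $Z_k$ converge almost surely to its mean. Let $h(U_0)$ be the probability of this convergence for a given initial state. Then $h(U_0)=\int h\,\dd P_k(U_0,\cdot)\to\int h\,\dd\mu=1$. Thus the law of large numbers holds for every~$U_0$. The heat flux over one interval is integrable by~\eqref{bound}, and the first assertion follows.

Suppose that $(\mu\otimes\ell)(\Sigma)=1$ for one selection. By Proposition~\ref{p-strong}(i), $\mu$ is stationary for every other selection, and so it is their common stationary measure. Otherwise $(\mu\otimes\ell)(\Sigma)<1$ for all selections, and we apply the law of large numbers to the indicator of $\{(U(k-1),\eta_k)\notin\Sigma\}$.

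For the last assertion we argue as Wang~\cite{Wan} did in the deterministic case. Let $\nu\ge1$. By Proposition~\ref{p-diss}, there is $Y$, independent of $\nu$ and $U_0$, that bounds $\Ra^2\sup\|T\|^2$ and $\int\|\nabla u\|^2$ on $[k-1,k]$ for all large~$k$. If $c_1\nu^2\ge Y$, Lemma~\ref{l-reg} shows that the solution is strong on all these intervals except possibly the first. This excludes the second alternative. \qed

\section{Observability for the linearised problem}
\label{s5}

In this section we prove Proposition~\ref{p-obs}. Throughout, $N$ is large. Since $\tau\ge(\ln N)^{-1/5}$, any fixed power of $\tau^{-1}$, and even $\exp(C\tau^{-4})$, is $N^{o(1)}$.

\subsection{Reduction to Cauchy data on the bottom plate}

Let $\varphi=(w,\psi)$ solve \eqref{dual} on $I$ with $\varphi(t_1)=\varphi_1$ and $\|\varphi_1\|\le1$. Then $\varphi(t_0)=\cR(t_1,t_0)^*\varphi_1$. For $p=0,1,2,3$, let $I_p$ be the closed interval of length $2^{-p-1}\tau$ centred at $t_0+\tau/4$. Choose $\gamma_p(t)$ supported inside $I_p$ and equal to $1$ on $I_{p+1}$, with $\gamma_p^{(k)}=O(\tau^{-k})$. By \eqref{smooth},
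$$
\Phi:=1+\|\varphi\|_{C^{21}(I_0\times D)}\lesssim\tau^{-C}.
$$
With $w'=(w_1,w_2)$, we introduce the traces
$$
g_0=\p_3\psi|_{x_3=0},\quad g_1=\p_3w'|_{x_3=0},\quad g_2=\p_3^2w'|_{x_3=0},\qquad
G_p=\sum_{i\le p}\|g_i\|_{C^3(I_{p+1}\times\T^2)}.
$$
Only $g_0$ is observed directly: for $\zeta$ supported in $I_0\times\T^2$, Green's formula gives
\begin{equation}\label{green}
(\varphi_1,\cA\zeta)=\iint\zeta g_0\,\dd x'\dd t .
\end{equation}

\begin{proposition}\label{p-traces}
There are $\alpha_0,\alpha_1,\alpha_2>0$ and a set $\Gamma$ as in Proposition~\ref{p-obs} such that, for $\eta\in\cO\setminus\Gamma$, inequalities \eqref{hyp} imply $G_p\le N^{-\alpha_p}$ for $p=0,1,2$.
\end{proposition}

\begin{proposition}\label{p-carl}
For all $\eta\in\cO$, we have $\|\varphi(t_0)\|\le\exp(C\tau^{-4})\,G_2$.
\end{proposition}

Together they give Proposition~\ref{p-obs} with $\alpha=\alpha_2/2$. The first is proved in Sections~\ref{s-bl} and~\ref{s-tr}, and the second in Section~\ref{s-carl}.

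\subsection{Thermal waves and their Reynolds stress}
\label{s-bl}

Let $Q$ be a large integer, $\kappa=1/Q$, and
$$
S_n=nx_1+\kappa n^2t,\qquad n\in Q\Z,\quad n>0.
$$
Then $\cos S_n$ is a basis function $e_j$ with $\langle j\rangle$ of order~$n^2$. Everything below applies equally with $x_2$ in place of~$x_1$.

The response to the wall temperature $e^{iS_n}$ is a boundary layer in the variable $z=nx_3$. Its leading profiles are $\vartheta_0=\exp(-\sqrt{1+i\kappa}\,z)$ and $v_0=(iW',0,W)$, where $W$ is the decaying solution of
\begin{equation}\label{W}
(i\kappa\nu^{-1}+1-\p_z^2)(1-\p_z^2)W=\Ra\,\vartheta_0,\qquad W(0)=W'(0)=0.
\end{equation}
The following computation is the source of all our control of the velocity.

\begin{lemma}\label{l-stress}
If $Q$ is large enough, then $m_p:=\int_0^\infty z^{p-1}\Re(iW'\overline W)\,\dd z>0$ for $p=1,2$.
\end{lemma}

\begin{proof}
The operator $(1-\p_z^2)^2$ with the boundary conditions in \eqref{W} is invertible on functions decaying like $e^{-z/2}$. Hence $W=\Ra\,(W_0+i\kappa W_1)+O(\kappa^2e^{-z/2})$, and likewise for $W'$, where
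$$
(1-\p_z^2)^2W_0=e^{-z},\qquad(1-\p_z^2)^2W_1=-\tfrac z2e^{-z}-\nu^{-1}(1-\p_z^2)W_0 .
$$
For a polynomial $P$, we have $(1-\p_z^2)(Pe^{-z})=(2P'-P'')e^{-z}$. This gives
$$
W_0=\tfrac18z^2e^{-z},\qquad W_1=\bigl(-\tfrac1{48}(1+\nu^{-1})z^3+cz^2\bigr)e^{-z}
$$
for some real $c$. Therefore, up to $O(\kappa^2e^{-z})$,
$$
\Re(iW'\overline W)=\kappa\Ra^2(W_0'W_1-W_1'W_0)=\tfrac1{384}\,\kappa\Ra^2(1+\nu^{-1})\,z^4e^{-2z}.\qedhere
$$
\end{proof}

We fix such a $Q$. Let $V[\zeta]=D_\eta U\,\zeta$ be the solution of \eqref{lin} on $J$ with $V(0)=0$; we allow $\zeta$ to be complex.

\begin{lemma}\label{l-bl}
There is an absolute integer $K_1$ such that the following holds, with $|A|_*=\|A\|_{C^{K_1}}$. If $A(t,x')$ is smooth and vanishes for $0\le t\le\frac14$, then
$$
V[Ae^{iS_n}]=e^{iS_n}\bigl(n^{-2}\tilde v,\tilde\vartheta\bigr)(t,x',nx_3)+V^{\rm rem},\qquad\sup_J\|V^{\rm rem}\|_{H^1}\lesssim n^{-20}|A|_*.
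$$
The profiles vanish for $(t,x')\notin\supp A$, and
$$
\bigl|\p_{t,x'}^\beta\bigl((\tilde v,\tilde\vartheta)-A\,(v_0,\vartheta_0)\bigr)\bigr|\lesssim n^{-1}|A|_*\,e^{-z/2}\quad\text{for }|\beta|\le20.
$$
\end{lemma}

\begin{proof}
Extend $U$ to $x_3\ge0$ with bounded derivatives. Substitute the ansatz, with $\pi=n^{-1}e^{iS_n}\tilde\pi$, into \eqref{lin}. For $Y=(\tilde v,\tilde\pi,\tilde\vartheta)$ we obtain $\cL_0Y=n^{-1}\cL_1Y$. Here $\cL_1$ is a differential operator in $(t,x',z)$ of order at most two, whose coefficients and their derivatives are bounded uniformly in~$n$, and the components of $\cL_0Y$ are
$$
(i\kappa+\nu-\nu\p_z^2)\tilde v+(i\tilde\pi,0,\p_z\tilde\pi)-\nu\Ra\,\tilde\vartheta\,\mathbf e_3,\qquad
i\tilde v_1+\p_z\tilde v_3,\qquad(i\kappa+1-\p_z^2)\tilde\vartheta .
$$

Consider $\cL_0$ on $z>0$, with Dirichlet conditions for $\tilde v$ and $\tilde\vartheta$. The equations for $\tilde\vartheta$ and $\tilde v_2$ are scalar and coercive. Eliminating $\tilde v_1$ and $\tilde\pi$ leaves the operator of \eqref{W} for $\tilde v_3$, with $\tilde v_3$ and $\p_z\tilde v_3$ prescribed at $z=0$. Its decaying null solutions are $e^{-z}$ and $\exp(-\sqrt{1+i\kappa/\nu}\,z)$, and their exponents are distinct. Thus $\cL_0$ is invertible on functions that are $O(e^{-z/2})$ together with their derivatives. Its inverse acts in $z$ only.

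The solution of $\cL_0Y_0=0$ with $\tilde\vartheta|_{z=0}=A$ has velocity $Av_0$ and temperature $A\vartheta_0$. Define $Y_j=\cL_0^{-1}\cL_1Y_{j-1}$ with zero boundary data, and let $Y=\sum_jn^{-j}Y_j$, with a sufficiently large absolute number of terms. The profiles then have the stated properties. The equations, the divergence condition and the conditions at $x_3=1$ hold up to errors $O(n^{-20}|A|_*)$ in~$C^2$. We remove the errors in the divergence and at $x_3=1$ by a stationary Stokes problem for the velocity and a function linear in $x_3$ for the temperature. What remains solves \eqref{lin} with zero data and a source $O(n^{-20}|A|_*)$ in~$L^2$, and the $H^1$ energy estimate completes the proof.
\end{proof}

The next lemma says that the interaction of two waves of equal frequency measures~$g_p$, once the preceding traces are known.

\begin{lemma}\label{l-int}
Let $\eta\in\cO'$, $p\in\{1,2\}$, and $n,n'\in Q\Z\cap[\Lambda,2\Lambda]$. Let $A$ be real, smooth and supported in $I_p\times\T^2$, and put
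$$
\cB_{nn'}=\bigl(\varphi_1,D_\eta^2U(t_1)[A\cos S_n,\cos S_{n'}]\bigr).
$$
Then $|\cB_{nn'}|\lesssim\Lambda^{-10}|A|_*\Phi$ for $n\ne n'$, and the first component $g_{p,1}$ of $g_p$ satisfies
\begin{equation}\label{diag}
\Bigl|n^{4+p}\cB_{nn}-m_p\iint A\,g_{p,1}\,\dd x'\dd t\Bigr|\lesssim|A|_*\bigl(\Lambda^{-1}\Phi+\Lambda^3G_{p-1}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
{\it Step 1: The second variation.} Let $(v,\vartheta)=V[A\cos S_n]$ and $(\hat v,\hat\vartheta)=V[\cos S_{n'}]$. The second derivative of $U$ solves \eqref{lin} with zero data and the source $-(v\cdot\nabla\hat v+\hat v\cdot\nabla v,\ v\cdot\nabla\hat\vartheta+\hat v\cdot\nabla\vartheta)$, which vanishes for $t\le t_0$. By duality and an integration by parts,
\begin{equation}\label{B}
\cB_{nn'}=\int_I\!\int_D\Bigl(e(w):v\otimes\hat v+\nabla\psi\cdot(v\hat\vartheta+\hat v\vartheta)\Bigr),\qquad e(w)=\nabla w+(\nabla w)^t .
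\end{equation}

{\it Step 2: Negligible terms.} Choose a smooth $\gamma(t)$ equal to $0$ on $[0,\frac14]$ and to $1$ on $[\frac38,1]$. Lemma~\ref{l-bl} applies to $V[A\cos S_n]$ and $V[\gamma\cos S_{n'}]$. The function $V[(1-\gamma)\cos S_{n'}]$ is $O(\Lambda^4)$ in $C(J,H)$ by Proposition~\ref{p-strong}(ii). It has zero boundary values for $t\ge\frac38$, so it is $O(\Lambda^4)$ in $C^{20}(I\times D)$ by smoothing.

Since $H^1\subset L^4$ and $\|\nabla\varphi\|_{L^2(I\times D)}\lesssim1$, the terms in \eqref{B} containing a remainder $V^{\rm rem}$ are $O(\Lambda^{-16}|A|_*)$. Every other term is supported in~$I_p$ and carries a factor $e^{\pm iS_n}$ or $e^{\pm i(S_n\pm S_{n'})}$. Its phase has time derivative of modulus at least $\Lambda$, unless it is $S_n-S_{n'}$ with $n=n'$. Twenty integrations by parts in $t$ show that the oscillating terms are $O(\Lambda^{-10}|A|_*\Phi)$. This settles the case $n\ne n'$.

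{\it Step 3: Expansion at the wall.} At $x_3=0$ we have $u=w=0$, $\psi=0$ and $\p_3u_3=\p_3w_3=0$. Differentiating the last equation of \eqref{dual} in $x_3$, and denoting by a prime the horizontal operators, we find there
\begin{gather*}
\p_3^2\psi=0,\qquad\p_3^3\psi=-(\p_t+\Delta')g_0,\\
\p_3^4\psi=\nu\Ra\diver'g_1-(\p_3^2u_3)\,g_0-2\,\p_3u\cdot\nabla'g_0 .
\end{gather*}
Taylor's formula and $\diver w=0$ now give, on $I_p\times D$ and for $p=1,2$,
\begin{gather*}
|\nabla\psi|\lesssim G_{p-1}+x_3^{p+2}\Phi,\\
\bigl|e(w)-x_3^{p-1}(g_p\otimes\mathbf e_3+\mathbf e_3\otimes g_p)\bigr|\lesssim G_{p-1}+x_3^p\Phi .
\end{gather*}

{\it Step 4: The resonant terms.} Let $n=n'$. The non-oscillating part of $v\hat\vartheta+\hat v\vartheta$ is $O(n^{-2}|A|_*e^{-nx_3})$. Its contribution to \eqref{B} is $O\bigl(|A|_*(n^{-3}G_{p-1}+n^{-5-p}\Phi)\bigr)$. The non-oscillating part of $v\otimes\hat v$ is
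$$
\tfrac12n^{-4}A\,\Re(v_0\otimes\overline{v_0})(nx_3)+O(n^{-5}|A|_*e^{-nx_3}).
$$
Contracting the first summand with $x_3^{p-1}(g_p\otimes\mathbf e_3+\mathbf e_3\otimes g_p)$ gives
$$
n^{-4}A\,g_{p,1}\,x_3^{p-1}\Re(iW'\overline W)(nx_3).
$$
Its integral is $n^{-4-p}m_p\iint Ag_{p,1}$, up to an exponentially small error. By Step~3, the remaining terms are $O\bigl(|A|_*(n^{-5}G_{p-1}+n^{-5-p}\Phi)\bigr)$. This proves \eqref{diag}.
\end{proof}

\subsection{Velocity field at the bottom plate}
\label{s-tr}

We prove Proposition~\ref{p-traces} by induction on~$p$. The function $\gamma_pg_p$ is $O(\tau^{-C})$ in $H^6(\T^3)$, and $H^5(\T^3)\subset C^3$. By interpolation, it suffices to bound $\|\gamma_pg_p\|_{H^{-M}}$ by a negative power of~$N$. For $p=0$, \eqref{green} and \eqref{hyp} give $\|\gamma_0g_0\|_{H^{-M}}\lesssim\tau^{-M}N^{-1}$.

Let $p\in\{1,2\}$, and suppose that $G_{p-1}\le N^{-\alpha_{p-1}}$. Put
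$$
\Lambda=N^\delta,\qquad\delta=\min\Bigl\{\frac{\alpha_{p-1}}5,\ \frac1{3M+2r+10}\Bigr\},\qquad L=\Lambda^{1/(10K_1)} .
$$
Fix $l\in\Z^3$ with $|l|\le L$, and let $A=\gamma_pe_l$. Then $|A|_*\Phi\le\Lambda^{1/8}$ for large~$N$. We shall show that, outside a set of measure $O(\Lambda^{-K})$ for every $K$, which does not depend on~$\varphi_1$,
\begin{equation}\label{coef}
\Bigl|\iint A\,g_{p,1}\,\dd x'\dd t\Bigr|\lesssim\Lambda^{-1/4}.
\end{equation}
Waves in the direction $x_2$ give the same bound for $g_{p,2}$. Taking the union of the $O(L^3)$ exceptional sets, we then get $\|\gamma_pg_p\|_{H^{-M}}\lesssim\Lambda^{-1/4}+L^{-M}\Phi$, which completes the induction.

\smallskip
{\it Step 1: Splitting the noise.} Let $\cN=Q\Z\cap[\Lambda,2\Lambda]$. Separating the corresponding terms in (D), we write
$$
\eta=\eta^0+h,\qquad h=\sum_{n\in\cN}a_n\xi_n\cos S_n .
$$
The numbers $a_n>0$ are comparable to $\Lambda^{-2r}$. The $\xi_n$ have density $\rho$ and are independent of each other and of~$\eta^0$. We discard the event $\max_n|\xi_n|>\Lambda^{1/8}$, whose probability is $O(\Lambda^{-K})$ for every~$K$. Then $\|h\|_{C^{k_0}}\lesssim\Lambda^{2k_0+2-2r}$, and the segment from $\eta\in\cO$ to $\eta^0$ lies in~$\cO'$.

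Let $\zeta_n=A\cos S_n$ and $X_n(\eta)=D_\eta U(t_1)\zeta_n=\cA\zeta_n$. We have $\|\zeta_n\|_{C^{k_0}}\lesssim\Lambda^{2k_0+1}$ and $\|\zeta_n\|_{H^M}\lesssim\Lambda^{3M}$. By \eqref{hyp} and the choice of $\delta$,
\begin{equation}\label{X1}
|(\varphi_1,X_n(\eta))|\lesssim N^{-1}\Lambda^{3M}\le\Lambda^{-2r-10}.
\end{equation}
Since $r\ge3k_0+8$, Taylor's formula at $\eta^0$ gives
\begin{equation}\label{X2}
\bigl\|X_n(\eta)-X_n(\eta^0)-D_\eta^2U(t_1)[\zeta_n,h]\bigr\|\lesssim\Lambda^{6k_0+5-4r}\le\Lambda^{-2r-10}.
\end{equation}

{\it Step 2: Eliminating the first variation.} The vectors $X_n(\eta^0)$ may be much larger than the second-order term in \eqref{X2}. However, they are almost linearly dependent. Indeed, $\zeta_n$ vanishes after $t_0+\tau/2$, so
$$
X_n(\eta^0)=\cR X_n',\qquad\cR=\cR(t_1,t_0+\tau/2),\qquad\|X_n'\|\lesssim\Lambda^{2k_0+1},
$$
where $\cR$ is computed at~$\eta^0$.

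Let $\mathsf s_d(\cR)$ be the distance from $\cR$ to the operators of rank less than~$d$. For any fixed $k$, we can write $\cR$ as a product of $k$ resolving operators over equal subintervals. Each maps $H$ to $H\cap H^1_0$ with norm $O(\tau^{-1/2})$, and the embedding of $H\cap H_0^1$ in $H$ has $\mathsf s_d\lesssim d^{-1/3}$. The inequality $\mathsf s_{i+j-1}(\cR'\cR'')\le\mathsf s_i(\cR')\mathsf s_j(\cR'')$ then yields $\mathsf s_d(\cR)\le C_k\tau^{-k/2}d^{-k/3}$. For $d=\lfloor\Lambda^{1/2}\rfloor$, this is $O(\Lambda^{-K})$ for every~$K$.

Choose at least $c\Lambda^{1/2}$ disjoint groups $\cN'\subset\cN$ of $d$ elements each, with $c>0$ fixed. An operator of rank less than $d$ annihilates a non-trivial combination of any $d$ vectors. So for each group there are real numbers $\mu_n$, $n\in\cN'$, such that
\begin{equation}\label{X3}
\sum_{n\in\cN'}|\mu_n|=1,\qquad\Bigl\|\sum_{n\in\cN'}\mu_nX_n(\eta^0)\Bigr\|\lesssim\Lambda^{-2r-10}.
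\end{equation}
They can be chosen as Borel functions of $\eta^0\in\cO'$. In particular, they depend neither on the $\xi_n$ nor on~$\varphi_1$.

\smallskip
{\it Step 3: Choice of a group.} The numbers $c_n=\Lambda^{2r+4+p}a_nn^{-4-p}$ are bounded above and below by positive constants. To each group we attach
$$
Z=\sum_{n\in\cN'}\mu_nc_n\xi_n .
$$
Some $|\mu_n|$ is at least $1/d$, and $\rho$ is bounded because $\rho'\in L^1$. Hence, for a small constant $c'>0$, the conditional probability of $|Z|<c'/d$ given $\eta^0$ is at most~$\frac12$. Given $\eta^0$, different groups are independent. Outside a set of measure $2^{-c\Lambda^{1/2}}$, there is therefore a group with $|Z|\gtrsim\Lambda^{-1/2}$. We fix it.

\smallskip
{\it Step 4: Conclusion.} Let $\varphi^0$ be the solution of \eqref{dual} with the coefficients corresponding to~$\eta^0$ and with $\varphi^0(t_1)=\varphi_1$. We mark its traces by the same superscript. The energy estimate gives $\|\varphi-\varphi^0\|\lesssim\|h\|_{C^{k_0}}\lesssim\Lambda^{-12}$ on~$I$. Both functions are $O(\tau^{-C})$ in $C^{21}(I_0\times D)$, so interpolation gives $\|\varphi-\varphi^0\|_{C^5(I_0\times D)}\lesssim\Lambda^{-5}$. Thus $G_{p-1}^0\lesssim\Lambda^{-5}$, and it suffices to prove \eqref{coef} for~$g_p^0$.

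Combining \eqref{X1}--\eqref{X3}, we obtain
$$
\Bigl|\sum_{n\in\cN'}\sum_{n'\in\cN}\mu_n\,a_{n'}\xi_{n'}\,\cB_{nn'}\Bigr|\lesssim\Lambda^{-2r-10},
$$
where $\cB_{nn'}$ is computed at~$\eta^0$. Multiply this by $\Lambda^{2r+4+p}$ and apply Lemma~\ref{l-int}. The right-hand side becomes $O(\Lambda^{-4})$, and the terms with $n\ne n'$ add up to $O(\Lambda^{-2})$. The errors in \eqref{diag} contribute $O(\Lambda^{1/8}\Lambda^{-7/8})$. Hence
$$
m_p\,|Z|\,\Bigl|\iint A\,g_{p,1}^0\,\dd x'\dd t\Bigr|\lesssim\Lambda^{-3/4}.
$$
Since $m_p>0$ and $|Z|\gtrsim\Lambda^{-1/2}$, this is \eqref{coef}. \qed

\subsection{Application of a Carleman estimate}
\label{s-carl}

It remains to prove Proposition~\ref{p-carl}. We shift time and rename $\tau$ so that $I_3=[0,\tau]$, and put $y=1-x_3$. As in Lemma~\ref{l-carl}, let
$$
\sigma(t)=\frac s{t^2(\tau-t)^2},\qquad\phi=\sigma(t)(y^2+2y-4),\qquad\varrho=e^{-4\sigma}.
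$$
The parameter $s$ is large, and the implicit constants depend neither on $s$ nor on~$\tau$. Note that $\sigma\ge s$ and $\phi\le-\sigma$, and that $e^\phi\le\varrho$ for $-\frac12\le y\le0$.

\smallskip
{\it Step 1: Weighted estimate.} Let $\omega=\curl w$. By \eqref{dual} and the identity $\Delta w=-\curl\omega$,
\begin{equation}\label{ineqs}
\begin{gathered}
|(\p_t+\nu\Delta)\omega|\lesssim|\nabla\omega|+|\nabla w|+|w|+|\nabla\psi|,\\
|\Delta w|\lesssim|\nabla\omega|,\qquad|(\p_t+\Delta)\psi|\lesssim|\nabla\psi|+|w| .
\end{gathered}
\end{equation}
At $x_3=0$ we have $\p_3w=(g_1,0)$ and $\p_3\psi=g_0$, as well as
$$
\omega=(-g_{1,2},\,g_{1,1},\,0),\qquad\p_3\omega=(-g_{2,2},\,g_{2,1},\,\p_1g_{1,2}-\p_2g_{1,1}).
$$
So if $f$ is a component of $\omega$, $w$ or $\psi$, its first-order Taylor polynomial in $x_3$ at the bottom is $O(G_2)$ in~$C^2$. Subtract this polynomial, and call the difference~$\tilde f$. Extend $\tilde f$ to $y<0$ as $3\tilde f(-y)-2\tilde f(-2y)$, multiplied by a cut-off equal to $1$ near $y=0$ and to $0$ for $y\le-\frac14$. This extension is bounded in $L^2$ and in~$H^2$.

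Apply Lemma~\ref{l-carl} to each extended function, with the operator appearing in \eqref{ineqs}, and add the results. For large $s$, the right-hand sides of \eqref{ineqs} are absorbed. Since $\sigma^3e^{2\phi}\lesssim1$, we get
\begin{equation}\label{C1}
\int_0^\tau\!\!\int_De^{2\phi}|\nabla\varphi|^2\lesssim G_2^2+\int_0^\tau\varrho^2\bigl(\|\varphi\|_{H^3}^2+\|\p_t\varphi\|_{H^1}^2\bigr).
\end{equation}
The last term comes from the region $y<0$.

\smallskip
{\it Step 2: The top plate.} Put $X=\int_0^\tau\varrho^2\sigma^3\|\nabla\varphi\|^2$, which is finite, and $h(t)=\sigma(t)^{-3/2}$. Since $|\sigma'|\le2\sigma^{3/2}$, we have $|h'|\le3/\sigma\le\frac12$. Thus $t\mapsto t+h(t)$ is a uniformly bi-Lipschitz map of $(0,\tau)$ onto itself, and $|\sigma(t+h(t))-\sigma(t)|\le4$. The weights at $t$ and $t+h(t)$ are therefore comparable. Using \eqref{smooth} with $l=1$ and $h=h(t)$, we obtain
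\begin{equation}\label{C2}
\int_0^\tau\varrho^2\bigl(\|\varphi\|_{H^3}^2+\|\p_t\varphi\|_{H^1}^2+\sigma^{3/2}\|\varphi\|_{H^2}^2\bigr)\lesssim X .
\end{equation}
Comparing values at $y$ and $y+\e$, we see that for $0<\e\le\frac12$
$$
\|\nabla\varphi\|^2\lesssim\|\nabla\varphi\|_{L^2(y>\e)}^2+\e^2\|\varphi\|_{H^2}^2 .
$$
Take $\e=\sigma^{-7/8}$. For $y>\e$ we have $e^{2\phi}\ge\varrho^2\exp(4\sigma^{1/8})$, while $\sigma^3\e^2\le s^{-1/4}\sigma^{3/2}$. So \eqref{C1} and \eqref{C2} give
$$
X\lesssim\Bigl(\sup_{\sigma\ge s}\sigma^3e^{-4\sigma^{1/8}}\Bigr)(G_2^2+X)+s^{-1/4}X .
$$
Fixing $s$ large enough, we conclude that $X\le G_2^2$.

\smallskip
{\it Step 3: Conclusion.} On the middle half of $I_3$, we have $\varrho^2\sigma^3\ge\exp(-C\tau^{-4})$. There, the energy estimate and Poincar\'e's inequality give $\|\varphi(t_0)\|\lesssim\|\varphi(t)\|\lesssim\|\nabla\varphi(t)\|$. This proves Proposition~\ref{p-carl} and completes the proofs of Theorems~\ref{t-tv} and~\ref{t-main}. \qed

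\section{Appendix}

\subsection{Harris' theorem}

We use the following known form of Harris' theorem; see~\cite{HMS}. It requires no continuity of the kernel.

\begin{theorem}\label{t-harris}
Let $P$ be a Markov kernel on a Polish space, and let $F\ge0$ be a Borel function such that $PF\le qF+C$ with $q<1$. Suppose that for every $R$ there are $n\ge1$ and $\delta>0$ such that $\|P^n(x,\cdot)-P^n(y,\cdot)\|_\var\le1-\delta$ whenever $F(x),F(y)\le R$. Then $P$ has a unique stationary measure $\mu$, the function $F$ is $\mu$-integrable, and
$$
\|P^k(x,\cdot)-\mu\|_\var\le C'e^{-\gamma k}(1+F(x)).
$$
The constants $C',\gamma>0$ depend only on the constants in the hypotheses.
\end{theorem}

\begin{proof}
With $K=C/(1-q)$, we have $P^nF\le qF+K$. Take $n$ and $\delta$ corresponding to $R=4K/(1-q)$, and put $d(x,y)=1+\frac\delta{4K}(F(x)+F(y))$ for $x\ne y$ and $d(x,x)=0$. Under a maximal coupling of $P^n(x,\cdot)$ and $P^n(y,\cdot)$, the mean of $d$ is at most $q'd(x,y)$ for some $q'<1$. This follows from the overlap if $F(x)+F(y)\le R$, and from the drift otherwise. Hence $P^n$ is a contraction for the total variation norm weighted by $1+\frac\delta{2K}F$, and the assertions follow.
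\end{proof}

\subsection{A Carleman estimate in a layer}

\begin{lemma}\label{l-carl}
Let $\Omega=\T^2\times(-\frac12,1)\ni(x',y)$ and $0<\tau\le1$. Put $\sigma=s\,t^{-2}(\tau-t)^{-2}$ and $\phi=\sigma(y^2+2y-4)$. Let $P=\Delta$ or $P=\p_t+\nu\Delta$, where $\nu>0$. There are $s_0$ and $C$, depending only on $\nu$, such that
$$
\int_0^\tau\!\!\int_\Omega e^{2\phi}\bigl(\sigma^3f^2+\sigma|\nabla f|^2\bigr)\le C\int_0^\tau\!\!\int_\Omega e^{2\phi}|Pf|^2
$$
for all $s\ge s_0$ and $f\in L^2((0,\tau),H^2_0(\Omega))\cap H^1((0,\tau),L^2(\Omega))$.
\end{lemma}

\begin{proof}
Consider $P=\p_t+\nu\Delta$; for $P=\Delta$, set $\nu=1$ and omit all time derivatives. By density, we may assume that $f$ is smooth. The function $v=e^\phi f$ vanishes to infinite order at $t=0$ and $t=\tau$, and $e^\phi Pf=P_+v+P_-v$, where
$$
P_+=\nu\Delta+\nu\phi_y^2-\phi_t,\qquad P_-=\p_t-2\nu\phi_y\p_y-\nu\phi_{yy}.
$$
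The first operator is symmetric and the second is antisymmetric. Computing their commutator, we find
$$
2\iint P_+v\,P_-v=\iint4\nu^2\phi_{yy}v_y^2+\bigl(4\nu^2\phi_y^2\phi_{yy}-4\nu\phi_y\phi_{yt}+\phi_{tt}\bigr)v^2 .
$$
Here $\phi_{yy}=2\sigma$, $\sigma\le\phi_y\le4\sigma$, $|\sigma'|\le2\sigma^{3/2}$ and $|\sigma''|\le10\sigma^2$. For large $s$, the right-hand side is at least $4\nu^2\iint\sigma^3v^2$. Hence $\iint(|P_+v|^2+\sigma^3v^2)\lesssim\iint e^{2\phi}|Pf|^2$. Multiplying $P_+v$ by $\sigma v$ and integrating gives the same bound for $\iint\sigma|\nabla v|^2$. Returning to $f$ completes the proof.
\end{proof}

\end{document}
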